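\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\ot}{\mathbin{\overline\otimes}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Tensor squares, ultrapowers, and property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there is a McDuff II$_1$ factor $M$ such that $M\ot M$ does not embed into any ultrapower of $M$. Thus Popa's free independence theorem has no analogue for commuting independence, even after tensoring with the hyperfinite factor $\cR$. The factor is $L(\Lambda_1*\Lambda_2)\ot\cR$ for two groups with property (T). The main step is a Bass--Serre theorem for ultrapowers: a character of a Kazhdan group that can be approximated in an amalgamated free product $M_1*_BM_2$ can be approximated in $M_1\ot\cR$ or in $M_2\ot\cR$. No assumption is made on $B$ or on relative commutants. As a second application, we show that if an amalgamated free product of two McDuff factors is locally universal, then so is one of the two factors.
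\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By a theorem of Popa \cite{Po1}, any two separable subalgebras of the ultrapower of a II$_1$ factor can be rotated into free position. In particular, $M*M$ embeds into $M^\omega$ for every separable II$_1$ factor $M$. This paper is about the corresponding problem for tensor products: does $M^\omega$ contain two commuting copies of $M$? Equivalently, do $M$ and $M\ot M$ have the same universal theory?

The answer is yes for the two extreme universal theories, that of the hyperfinite II$_1$ factor $\cR$ and that of the locally universal factors of \cite{FHS}. These theories are distinct by \cite{JNVWY}, and Goldbring and Hart \cite{GH} used undecidability to produce an infinite chain of theories between them. Little is known about the closure properties of the intermediate theories. Farah, Jekel, and Pi \cite{FJP} asked whether $M_2(\mathbb C)\otimes M$ always embeds into $M^\omega$; see also \cite[Problem 42]{KE}. Their question concerns the room available beside a copy of $M$, and it is trivial for McDuff factors. The problem for tensor squares is not removed by tensoring with $\cR$, and it is this stabilized problem that we settle. We have not found it stated in print, and our result has no bearing on the question from \cite{FJP} itself.

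We prove that \emph{there are groups $\Lambda_1$ and $\Lambda_2$ with property (T) such that $L(\Lambda_1\times\Lambda_2)$ does not embed into any ultrapower of the McDuff factor $M=L(\Lambda_1*\Lambda_2)\ot\cR$}. In particular, $M\ot M$ does not embed into any ultrapower of $M$.

For exact embeddings, one would prove such a statement with the theorem of Ioana, Peterson, and Popa \cite{IPP}, which locates a rigid subalgebra of an amalgamated free product in one of the two sides. For approximate embeddings the usual argument breaks down. It moves along a deformation in small steps, each step has a cost, and the number of steps is unrelated to the quality of the approximation. Peterson \cite{Pe} overcame this difficulty for property (T) subfactors whose relative commutant in the ultrapower is a factor, and he obtained Bass--Serre rigidity results from this. To rule out all embeddings, we need a theorem with no such hypothesis.

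In Section 2, we fix notation for traces and correspondences. Section 3 contains the analytic part of the paper. We show that almost central vectors for an approximate representation of a Kazhdan group survive arbitrarily many tensor squarings, with constants independent of the number of squarings. The proof selects almost invariant pieces greedily and improves each one by property (T). This scheme is due to Kun \cite{Ku}, and Alekseev, Liu, and Thom \cite{ALT} proved a version of his decomposition theorem for matrix algebras. We claim no novelty for the scheme or for separating overlapping pieces by resolvents. What is different here is that the pieces are ordered by their level in a tower of correspondences rather than by their size, so that no decomposition into expanders is needed.

In Section 4, we deduce that a character of a Kazhdan group which is approximable in $(M_1*_BM_2)\ot\cR$ is approximable in $M_1\ot\cR$ or in $M_2\ot\cR$. It follows that amalgamation cannot create a locally universal algebra out of McDuff factors that are not locally universal. In Section 5, we construct $\Lambda_1$ and $\Lambda_2$ from the undecidability theorem for linear system games \cite{LIN}. The two parts are combined in Section 6.

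We assume familiarity with tracial von Neumann algebras, their ultrapowers, and relative tensor products, for which \cite{AP} is a reference. Section 5 also uses the recursion theorem from computability theory.

\section{Traces and correspondences}

\subsection{Reminders on traces and ultrapowers}

Tracial von Neumann algebras other than ultrapowers have separable predual, and embeddings are unital and trace-preserving. We fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$. A separable algebra that embeds into some ultrapower of $M$ also embeds into $M^\omega$. A II$_1$ factor $M$ is \textbf{McDuff} if $M\cong M\ot\cR$, in which case $M$ is isomorphic to all of its amplifications.

\begin{defn}
Let $\Gamma$ be a countable group.
\begin{enumerate}
\item A \textbf{trace} on $\Gamma$ is a positive definite, conjugation invariant function $\varphi$ with $\varphi(1)=1$. A \textbf{character} is an extreme trace.
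\item A trace $\psi$ is \textbf{dominated} by $\varphi$ if $C\varphi-\psi$ is positive definite for some $C>0$.
\item A trace $\varphi$ is \textbf{approximable in} $M$ if $\varphi=\tau\circ\pi$ for some homomorphism $\pi\colon\Gamma\to U(M^\omega)$.
\end{enumerate}
\end{defn}

A trace is a character precisely when it generates a factor, and a character dominates no trace other than itself. The traces approximable in $M$ form a compact set for pointwise convergence. If $M$ is McDuff, this set is also convex, as one sees by using $pMp\oplus(1-p)M(1-p)\subseteq M$.

\subsection{Marginals}

If $\xi$ is a vector in a normal left $M$-module, its \textbf{left marginal} is the element $\ell(\xi)\in L^1(M)_+$ for which
\[
\ip{x\xi}{\xi}=\tau(x\ell(\xi))\qquad(x\in M).
\]
Note that $\ell(y\xi)=y\ell(\xi)y^*$. Cutting $\xi$ by spectral projections of $\ell(\xi)$ shows that the vectors with bounded left marginal are dense. The \textbf{right marginal} of a vector in a right module is defined in the same way.

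A \textbf{correspondence} over $M$ is a normal Hilbert $M$-$M$ bimodule. A vector in a correspondence is \textbf{tracial} if both marginals equal $1$, and \textbf{subtracial} if both are at most $1$. Elements of small $2$-norm act on subtracial vectors with small error. This is why uniformly bounded vectors are the ones used to form ultraproducts of correspondences \cite{GHS,Pe}.

Given a finite tuple $u=(u_s)_{s\in S}$ of unitaries in $M$, the \textbf{energy} of a vector $\xi$ in a correspondence is
\[
\cE_u(\xi):=\sum_{s\in S}\|u_s\xi u_s^*-\xi\|^2.
\]

\subsection{Squaring a vector}

We use the Araki--Yamagami inequality \cite{AY}
\begin{equation}\label{AY}
\big\||a^*|-|b^*|\big\|_2\leq\sqrt2\,\|a-b\|_2
\end{equation}
in the $L^2$-space of a semifinite algebra. It follows by applying the inequality $\||x|-|y|\|_2\leq\|x-y\|_2$, valid for self-adjoint $x$ and $y$, to the matrices $\left(\begin{smallmatrix}0&a\\a^*&0\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&b\\b^*&0\end{smallmatrix}\right)$.

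\begin{lem}\label{square}
Let $H$ be a correspondence over $M$. For each $\xi\in H$, there is $\widehat\xi\in H\otimes_M\overline H$ such that both marginals of $\widehat\xi$ equal $\ell(\xi)$ and $\cE_u(\widehat\xi)\leq2\cE_u(\xi)$ for every tuple $u$.
\end{lem}

\begin{proof}
Let $\mathcal L$ be the commutant of the right action on $H\oplus L^2(M)$, with its canonical trace $\Tr$, and let $e$ be the projection onto $H$. There are standard identifications of correspondences
\[
H=eL^2(\mathcal L)(1-e),\qquad H\otimes_M\overline H=eL^2(\mathcal L)e.
\]
Set $\widehat\xi:=|\xi^*|$. Both of its marginals represent the functional $x\mapsto\Tr(x\xi\xi^*)=\ip{x\xi}{\xi}$. The map $\xi\mapsto\widehat\xi$ commutes with conjugation by unitaries of $M$, so the energy estimate follows from \eqref{AY}.
\end{proof}

\section{Towers of correspondences}

\subsection{An orthogonalization lemma}

The next lemma removes from each vector in an ordered family the part already covered by its predecessors. It is essential that the constants do not depend on the length of the family.

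Let $I$ be a countable linearly ordered set. For $i\in I$, let $\eta_i$ be a vector in a normal left $M$-module $K_i$. Suppose that $\ell(\eta_i)\leq1$ and $\sum_i\|\eta_i\|^2<\infty$. Put
\begin{equation}\label{resolvent}
T_i:=\sum_{k<i}\ell(\eta_k),\qquad R_i:=(1+T_i)^{-1},\qquad\zeta_i:=R_i\eta_i.
\end{equation}
Also put $T:=\sum_k\ell(\eta_k)$ and $R:=(1+T)^{-1}$. The sums converge in $L^1(M)$.

\begin{lem}\label{orth}
With this notation:
\begin{enumerate}
\item $1-R\leq\sum_i\ell(\zeta_i)\leq2$.
\item If $\eta_i'\in K_i$ is a second family satisfying the same assumptions, with associated vectors $\zeta_i'$, then
\[
\sum_i\|\zeta_i-\zeta_i'\|^2\leq5\sum_i\|\eta_i-\eta_i'\|^2.
\]
\end{enumerate}
\end{lem}

\begin{proof}
As finite subsets increase to $I$, the corresponding resolvents converge strongly. By dominated convergence, we may thus assume that $I=\{1,\ldots,m\}$. Write $R_{m+1}:=R$.

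The module generated by $\eta_i$ and $\eta_i'$ embeds into $L^2(M)\oplus L^2(M)$. We may therefore regard $\eta_i$ as a row of length two over $M$ with $\eta_i\eta_i^*=\ell(\eta_i)\leq1$, and likewise for $\eta_i'$. The $2$-norm of a matrix over $M$ will mean the $\ell^2$-sum of the $2$-norms of its entries.

We have
\[
R_i-R_{i+1}=\zeta_i(1+\eta_i^*R_i\eta_i)^{-1}\zeta_i^*,\qquad0\leq\eta_i^*R_i\eta_i\leq1.
\]
Hence $R_i-R_{i+1}\leq\zeta_i\zeta_i^*\leq2(R_i-R_{i+1})$, and (1) follows by summation.

For (2), form the rows $X:=(\eta_1,\ldots,\eta_m)$ and $Z:=(\zeta_1,\ldots,\zeta_m)$. Let $C$ be the block upper triangular matrix with $C_{ii}=1$ and $C_{ki}=-\eta_k^*\zeta_i$ for $k<i$. Since $\eta_i-T_i\zeta_i=\zeta_i$, we have $XC=Z$. Consequently,
\[
(1+X^*X)C=C+X^*Z
\]
is block lower triangular, with diagonal blocks $1+\eta_i^*R_i\eta_i$. The same is then true of $C^*(1+X^*X)C$. This last matrix is self-adjoint, so it is block diagonal. It follows that $C^*C\leq2$.

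Use primes for the objects attached to the second family, and set $d_i:=\eta_i-\eta_i'$ and $D:=X-X'$. A subscript $<i$ denotes the truncation of a row. From $T_i-T_i'=\sum_{k<i}(d_k\eta_k^*+\eta_k'd_k^*)$, we get
\[
(1+T_i')(\zeta_i-\zeta_i')=d_i-(T_i-T_i')\zeta_i=(DC)_i-X'_{<i}D_{<i}^*\zeta_i.
\]
Now $\|R_i'\|\leq1$ and $\|R_i'X'_{<i}\|^2=\|R_i'T_i'R_i'\|\leq1/4$. Moreover, by (1),
\[
\sum_i\|D_{<i}^*\zeta_i\|_2^2\leq\sum_i\tau(DD^*\zeta_i\zeta_i^*)\leq2\|D\|_2^2.
\]
Therefore
\[
\|Z-Z'\|_2\leq\|DC\|_2+\tfrac{1}{\sqrt2}\|D\|_2\leq\tfrac{3}{\sqrt2}\|D\|_2,
\]
which proves (2).
\end{proof}

\subsection{Property (T)}

For the rest of this section, $\Gamma$ is a Kazhdan group with finite generating set $S$, and $F_S$ is the free group on $S$. A \textbf{relator} is any element of the kernel of $F_S\to\Gamma$. Fix $0<c\leq1/16$ with the following property: in every unitary representation $\rho$ of $\Gamma$, a unit vector $\xi$ satisfying $\sum_s\|\rho(s)\xi-\xi\|^2\leq c$ is within $1/5$ of an invariant vector.

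\begin{lem}\label{improve}
For every $\epsilon>0$, there are a finite set $W$ of relators and $L>0$ such that the following holds. If $\rho$ is a unitary representation of $F_S$ and $\xi\neq0$ satisfies
\[
\sum_{s\in S}\|\rho(s)\xi-\xi\|^2+L\sum_{w\in W}\|\rho(w)\xi-\xi\|^2\leq c\|\xi\|^2,
\]
then there is a vector $\eta$ with
\[
\|\eta-\xi\|<\tfrac14\|\xi\|\quad\text{and}\quad\sum_{s\in S}\|\rho(s)\eta-\eta\|^2<\epsilon\|\eta\|^2.
\]
\end{lem}

\begin{proof}
Suppose not, and choose unit counterexamples $\xi_k$ for $L=k$ and for finite sets $W_k$ increasing to the set of all relators. Along a subsequence, their positive definite functions converge pointwise to a positive definite function on $\Gamma$. The GNS vector $\xi$ of the limit is within $1/5$ of its projection onto the invariant vectors. This projection lies in the closed convex hull of the orbit of $\xi$. Hence some finite convex combination of translates of $\xi$ satisfies both strict inequalities. These involve only finitely many values of the positive definite function, so the same combination works for some $\xi_k$, a contradiction.
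\end{proof}

\subsection{Descending a tower}

\begin{defn}
A \textbf{tower} over $M$ is a sequence $(H_j)_{j\geq0}$ of correspondences such that:
\begin{enumerate}
\item $H_{j+1}\otimes_M\overline{H_{j+1}}$ embeds into $H_j$ for every $j$;
\item there are tracial vectors $\xi_j\in H_j$ with $\|x\xi_j-\xi_jx\|\to0$ for every $x\in M$.
\end{enumerate}
\end{defn}

No rate of convergence is assumed in (2). Here is the main result of this section.

\begin{thm}\label{descent}
For every $\theta>0$, there are a finite set $W$ of relators and $\delta>0$ with the following property. Suppose that $M$ is a tracial von Neumann algebra, $(H_j)$ is a tower over $M$, and $u\in U(M)^S$ satisfies $\|w(u)-1\|_2\leq\delta$ for all $w\in W$. Then there is a subtracial vector $\zeta\in H_0^{\oplus\infty}$ with
\[
\|\zeta\|^2\geq\tfrac18\quad\text{and}\quad\cE_u(\zeta)\leq\theta.
\]
\end{thm}

\begin{proof}
Set $\gamma:=c/200$ and choose $\epsilon>0$ so that
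\[
26|S|\sqrt\epsilon/\gamma\leq c/10,\qquad130\epsilon/\gamma\leq\min\{c/10,\theta\}.
\]
Take $W$ and $L$ from Lemma \ref{improve}, and choose $\delta$ with $2L|W|\delta^2\leq c/50$. Given $M$, $(H_j)$ and $u$, write $\cE:=\cE_u$ and
\[
h:=2L\sum_{w\in W}|w(u)-1|^2.
\]
Then $\tau(h)\leq c/50$, and every vector $\xi$ in a correspondence satisfies
\begin{equation}\label{relators}
L\sum_{w\in W}\|w(u)\xi w(u)^*-\xi\|^2\leq\ip{h\xi}{\xi}+\ip{\xi h}{\xi}.
\end{equation}

We construct integers $j_i\geq1$ and nonzero vectors $\eta_i\in H_{j_i}$ by recursion on countable ordinals $i$. At stage $i$, let $T_i:=\sum_{k<i}\ell(\eta_k)$ and $G_i:=(1+\gamma T_i)^{-1}$. Call a nonzero vector $\xi$ \textbf{admissible} at this stage if
\begin{equation}\label{admissible}
\cE(\xi)+\ip{h\xi}{\xi}+\ip{\xi h}{\xi}+\|(1-G_i)\xi\|^2\leq c\|\xi\|^2.
\end{equation}
If no $H_j$ with $j\geq1$ contains an admissible vector, we stop. Otherwise, let $j_i\geq1$ be \emph{least} such that $H_{j_i}$ contains an admissible vector $\xi$. By \eqref{relators} and Lemma \ref{improve}, there is $\eta_i\in H_{j_i}$ with
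\[
\|\eta_i-\xi\|<\tfrac14\|\xi\|,\qquad\cE(\eta_i)<\epsilon\|\eta_i\|^2.
\]
After perturbing $\eta_i$ and then rescaling both vectors, we may assume that $\ell(\eta_i)\leq1$.

\medskip
\noindent\textbf{Claim 1:} At every stage $\sum_k\|\eta_k\|^2\leq13/\gamma$, and the recursion stops at a countable ordinal.

\noindent\textbf{Proof of Claim 1:} Since $c\leq1/16$, the vectors chosen at stage $i$ satisfy
\[
\|G_i\eta_i\|\geq\|\xi\|-\|(1-G_i)\xi\|-\|\xi-\eta_i\|\geq\tfrac12\|\xi\|\geq\tfrac25\|\eta_i\|.
\]
As long as $\sum_k\|\eta_k\|^2$ is finite, Lemma \ref{orth}(1) applies to the family $(\sqrt\gamma\,\eta_k)$ and gives $\gamma\sum_k\|G_k\eta_k\|^2\leq2$. This proves the bound at successor stages, and the bound passes to limit stages. In particular, each $T_i$ is well defined. Since the $\eta_i$ are nonzero, there can be only countably many of them. This proves Claim 1.
\medskip

We now use the notation \eqref{resolvent} for the completed family, and set $G:=(1+\gamma T)^{-1}$. By functional calculus,
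\begin{equation}\label{small}
\|(1-G_i)R_i\|\leq\gamma,\qquad\|(1-G)R\|\leq\gamma.
\end{equation}

\noindent\textbf{Claim 2:} $\tau(R)\leq1/2$.

\noindent\textbf{Proof of Claim 2:} For $s\in S$, the resolvent identity and Claim 1 give
\[
\begin{split}
\|u_sRu_s^*-R\|_2^2&\leq\|u_sRu_s^*-R\|_1\leq\|u_sTu_s^*-T\|_1\\
&\leq2\sum_i\|\eta_i\|\,\|u_s\eta_iu_s^*-\eta_i\|\leq26\sqrt\epsilon/\gamma.
\end{split}
\]
Let $\xi_j$ be the tracial vectors of the tower. For $j\geq1$, the vector $R\xi_j$ is not admissible at the final stage. Its squared norm is $\tau(R^2)$, and each of the two terms involving $h$ in \eqref{admissible} is at most $\tau(h)$. Letting $j\to\infty$ and using \eqref{small}, we obtain
\[
c\,\tau(R^2)\leq26|S|\sqrt\epsilon/\gamma+2\tau(h)+\gamma^2\leq c/4.
\]
This proves Claim 2.
\medskip

By Lemma \ref{orth}(1) and Claim 2,
\[
\sum_i\|\zeta_i\|^2\geq\tfrac12,\qquad\sum_i\ip{h\zeta_i}{\zeta_i}\leq2\tau(h).
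\]
Next apply Lemma \ref{orth}(2) with $\eta_i':=u_s\eta_iu_s^*$, for which $\zeta_i'=u_s\zeta_iu_s^*$. Together with Claim 1 and \eqref{small}, this gives
\[
\sum_i\cE(\zeta_i)\leq65\epsilon/\gamma,\qquad\sum_i\|(1-G_i)\zeta_i\|^2\leq13\gamma.
\]

Regard the vector $\widehat\zeta_i$ from Lemma \ref{square} as an element of $H_{j_i-1}$. If $j_i\geq2$, then by minimality it was not admissible at stage $i$. Both of its marginals equal $\ell(\zeta_i)$, so
\[
c\|\zeta_i\|^2\leq2\cE(\zeta_i)+2\ip{h\zeta_i}{\zeta_i}+\|(1-G_i)\zeta_i\|^2.
\]
Summing over these indices, we find that
\[
c\sum_{j_i\geq2}\|\zeta_i\|^2\leq130\epsilon/\gamma+4\tau(h)+13\gamma\leq c/4.
\]
Hence $\sum_{j_i=1}\|\zeta_i\|^2\geq1/4$. The vector
\[
\zeta:=\frac1{\sqrt2}\bigoplus_{j_i=1}\widehat\zeta_i\in H_0^{\oplus\infty}
\]
is subtracial by Lemma \ref{orth}(1). It satisfies $\|\zeta\|^2\geq1/8$ and $\cE(\zeta)\leq65\epsilon/\gamma\leq\theta$.
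\end{proof}

\section{Amalgamated free products}

\subsection{A tower from semicircular systems}\label{semicircular}

In this subsection and the next, we fix McDuff factors $M_1$ and $M_2$ with a common von Neumann subalgebra $B$ on which their traces agree. Let $N:=M_1\oplus M_2$, with equal weights on the two summands, and embed $B$ diagonally into $N$.

For a separable real Hilbert space $K$, let $\mathcal S(K)$ be the algebra generated by a free semicircular system over $K$ \cite{VDN}, and set
\[
P(K):=N*_B(B\ot\mathcal S(K)).
\]
An isometry $a$ between real Hilbert spaces induces an embedding $P(a)$ which is the identity on $N$. We have $P(0)=N$ and
\begin{equation}\label{functor}
P(K_0\oplus K_1\oplus K_2)=P(K_0\oplus K_1)*_{P(K_0)}P(K_0\oplus K_2).
\end{equation}
Put $P:=P(\mathbb R^2)$.

\begin{lem}\label{corner}
The algebra $M_1*_BM_2$ embeds into $P$.
\end{lem}

\begin{proof}
Let $p:=1\oplus0\in N$. The algebra generated by $p$ and $\mathcal S(\mathbb R^2)$ is the II$_1$ factor $D:=\mathbb C^2*\mathcal S(\mathbb R^2)$, and
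\[
P=N*_{B\otimes\mathbb C^2}(B\ot D).
\]
Choose $v\in D$ with $vv^*=p$ and $v^*v=1-p$. The element $v$ commutes with $B$. Moreover, $v$, $v^*$ and the elements of $M_1\ominus B$ and $M_2\ominus B$ all have zero expectation onto $B\otimes\mathbb C^2$. It follows that $M_1$ and $vM_2v^*$ are free over $Bp$ in $pPp$. Finally, $P\cong M_2(\mathbb C)\otimes pPp$.
\end{proof}

Fix an infinite-dimensional $K$. Given isometries $a,b\colon\mathbb R^2\to K$, let $H(a,b)$ be the correspondence $L^2(P(K))$ over $P$, with the left action given by $P(a)$ and the right action given by $P(b)$. If $a^*b=r\cdot1$ with $0\leq r<1$, then $H(a,b)$ depends only on $r$ up to isomorphism, and we denote it by $H^r$.

\begin{lem}\label{tower}
Let $r_0:=1/\sqrt2$ and $r_{j+1}:=\sqrt{r_j}$. Then $(H^{r_j})_{j\geq0}$ is a tower over $P$.
\end{lem}

\begin{proof}
The conjugate of $H(a,b)$ is $H(b,a)$. Let $K_0:=b(\mathbb R^2)$ and $K':=K\ominus K_0$. Multiplication embeds $H(a,b)\otimes_PH(b,a)$ into the $L^2$-space of
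\[
P(K)*_{P(K_0)}P(K)=P(K_0\oplus K'\oplus K').
\]
The two actions come from the two copies $a_1,a_2$ of $a$, and $a_1^*a_2=a^*bb^*a=r^2\cdot1$. Thus $H^r\otimes_P\overline{H^r}$ embeds into $H^{r^2}$.

The vector $1\in H^r$ is tracial. We can realize $H^r$ with $a$ fixed and $b=ra+\sqrt{1-r^2}\,a'$, where $a'$ is an isometry with range orthogonal to that of $a$. As $r\to1$, we then have $\|P(a)(x)-P(b)(x)\|_2\to0$ for polynomials $x$ in $N$ and the semicircular generators, and hence for all $x\in P$.
\end{proof}

\subsection{Induced correspondences}

We call a correspondence over $P$ \textbf{induced} if it has the form
\[
L^2(P)\otimes_NH\otimes_NL^2(P)
\]
for some correspondence $H$ over $N$. This class is closed under direct sums and conjugates. By \eqref{functor} and the decomposition of a free product over $N$ into reduced words, both $H^0$ and $L^2(P(K))\ominus L^2(P)$ are induced. In the latter, $P$ is included by means of any isometry $\mathbb R^2\to K$.

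The following is a form of Connes' argument for extracting almost invariant projections \cite{Co}.

\begin{lem}\label{connes}
Let $\Gamma$ be a group with finite generating set $S$, let $\pi\colon\Gamma\to U(P^\omega)$ be a homomorphism, and let $u_n\in U(P)^S$ be lifts of the generators. Suppose that $\eta_n$ are vectors in induced correspondences such that
\[
\lim_\omega\|\eta_n\|>0,\qquad\lim_\omega\cE_{u_n}(\eta_n)=0,
\]
and that either all the left marginals or all the right marginals are at most $1$. Then some trace dominated by $\tau\circ\pi$ is approximable in $M_1$ or in $M_2$.
\end{lem}

\begin{proof}
Passing to conjugates if necessary, we assume that $\ell(\eta_n)\leq1$. Let $\cN:=\langle P,e_N\rangle$ be the basic construction, with its trace $\Tr$. It acts normally on every induced correspondence, extending the left action and commuting with the right action. Let $a_n\in L^1(\cN)_+$ be the density of the vector functional of $\eta_n$. Then $\Tr(a_nx)\leq\tau(x)$ for $x\in P_+$, and
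\begin{equation}\label{invariant}
\lim_\omega\|u_{n,s}a_nu_{n,s}^*-a_n\|_1=0\qquad(s\in S).
\end{equation}

We have $\cN=\cN_1\oplus\cN_2$, where every nonzero finite corner of $\cN_i$ is an amplification of $M_i$, and so is isomorphic to $M_i$. Cut $a_n$ by a central projection on which the limiting mass is positive, and normalize. After relabelling, we may assume that $a_n\in L^1(\cN_1)$, that $\Tr(a_n)=1$, and that $\Tr(a_n\,\cdot)\leq C\tau$ on $P$ for a constant $C$. Thus $(x_n)\mapsto\lim_\omega\Tr(a_nx_n)$ is a well-defined state on $P^\omega$. By \eqref{invariant}, its composition with $\pi$ is a trace $\psi$, and $\psi$ is dominated by $\tau\circ\pi$.

We show that $\psi$, regarded as a trace on $F_S$, is approximable in $M_1$. This suffices, since a representation with this trace factors through $\Gamma$. If it is not, the Hahn--Banach theorem gives $f\in\mathbb C[F_S]$ such that $\re\psi(f)>0$ while $\re\tau(f(v))\leq0$ for all $v\in U(M_1)^S$.

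Let $q\in\cN_1$ be a nonzero finite projection. Choose a unitary $v_s\in q\cN_1q$ extending the polar part of $qu_{n,s}q$. Then
\[
\|v_s-u_{n,s}q\|_2=\|v_s^*-u_{n,s}^*q\|_2\leq2\|[u_{n,s},q]\|_2.
\]
Since $q\cN_1q\cong M_1$, we have $\re\Tr(f(v))\leq0$. Replacing one letter at a time, we obtain
\[
\re\Tr(qf(u_n))\leq C_f\|q\|_2\sum_s\|[u_{n,s},q]\|_2,
\]
where $C_f$ depends only on $f$. Apply this to $q_t:=1_{(t,\infty)}(a_n)$ and integrate over $t>0$. As $\int_0^\infty\|q_t\|_2^2\,dt=1$, we get
\[
\re\Tr(a_nf(u_n))\leq C_f\sum_s\Big(\int_0^\infty\|[u_{n,s},q_t]\|_2^2\,dt\Big)^{1/2}.
\]
By \cite[Lemma 1.2.6]{Co} and the Powers--St\o rmer inequality, the integral is at most $2\|u_{n,s}a_nu_{n,s}^*-a_n\|_1^{1/2}$. Hence $\re\psi(f)\leq0$ by \eqref{invariant}, a contradiction.
\end{proof}

\subsection{Kazhdan groups in ultrapowers of amalgams}

\begin{thm}\label{bassserre}
Let $M_1$ and $M_2$ be II$_1$ factors with a common tracial von Neumann subalgebra $B$. Let $\Gamma$ be a Kazhdan group and let $\varphi$ be a trace on $\Gamma$ which is approximable in $(M_1*_BM_2)\ot\cR$. Then some trace dominated by $\varphi$ is approximable in $M_1\ot\cR$ or in $M_2\ot\cR$. If $\varphi$ is a character, this trace is $\varphi$ itself.
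\end{thm}

\begin{proof}
Tensoring $M_1$, $M_2$ and $B$ with $\cR$, we may assume that $M_1$ and $M_2$ are McDuff and that $\varphi$ is approximable in $M_1*_BM_2$. We use the notation of Subsection \ref{semicircular}. By Lemma \ref{corner}, $\varphi=\tau\circ\pi$ for some $\pi\colon\Gamma\to U(P^\omega)$. Let $u_n\in U(P)^S$ be lifts of the generators. It suffices to find vectors as in Lemma \ref{connes}.

Fix isometries $a,a'\colon\mathbb R^2\to K$ with orthogonal ranges, and set
\[
b:=(a+a')/\sqrt2,\qquad b':=(a-a')/\sqrt2.
\]
By Theorem \ref{descent} and Lemma \ref{tower}, there are subtracial vectors $\zeta_n\in H(a,b)^{\oplus\infty}$ with
\[
\lim_\omega\|\zeta_n\|^2\geq\tfrac18,\qquad\lim_\omega\cE_{u_n}(\zeta_n)=0.
\]
We finish with one step of Popa's reflection argument \cite{Po2}. Identify $P$ with its image under $P(a)$ in $Q:=P(K)$, and write $\alpha:=P(b)$ and $\alpha':=P(b')$. The reflection of $K$ in $a(\mathbb R^2)$ induces an automorphism $\beta$ of $Q$ which fixes $P$ pointwise and satisfies $\beta\circ\alpha=\alpha'$. All operations on elements of $L^2(Q)^{\oplus\infty}$ below are performed coordinatewise.

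Write $\zeta_n=d_nv_n$, where $d_n:=|\zeta_n^*|$ and the coordinates of $v_n$ are unitaries in $Q$. For the untwisted actions of $P$ on $L^2(Q)^{\oplus\infty}$, we have $\ell(d_n)=\ell(\zeta_n)\leq1$, and the energy of $d_n$ tends to $0$ by \eqref{AY}. Both properties pass to $d_n-E_P(d_n)$, which lies in an induced correspondence. If the norms of these vectors have a positive limit, Lemma \ref{connes} applies. We may therefore assume that the limit is $0$, whence
\begin{equation}\label{fixed}
\lim_\omega\|d_n-\beta(d_n)\|=0.
\end{equation}

Set $\eta_n:=\beta(v_n)^*d_nv_n$, regarded as a vector in $H(b',b)^{\oplus\infty}$. This correspondence is induced, because $b$ and $b'$ have orthogonal ranges. Since $|\eta_n|=|\zeta_n|$, the vectors $\eta_n$ and $\zeta_n$ have the same norm and the same right marginal.

It remains to estimate the energy of $\eta_n$, for which we drop the index $n$. Given $x\in U(P)$, put $d':=xdx^*$, $v':=xv\alpha(x)^*$ and $\zeta':=d'v'=x\zeta\alpha(x)^*$. Consider the five vectors
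\[
\eta=\beta(v)^*\zeta,\quad\beta(v)^*d'v',\quad\beta(\zeta)^*v',\quad\beta(\zeta')^*v',\quad\beta(v')^*d'v'.
\]
The last one equals $\alpha'(x)\eta\alpha(x)^*$. The consecutive distances are
\[
\|\zeta-\zeta'\|,\quad\|d'-\beta(d)\|,\quad\|\zeta-\zeta'\|,\quad\|d-\beta(d)\|.
\]
As $\|d'-d\|\leq\sqrt2\|\zeta-\zeta'\|$, we conclude that
\[
\|\alpha'(x)\eta\alpha(x)^*-\eta\|\leq4\|x\zeta\alpha(x)^*-\zeta\|+2\|d-\beta(d)\|.
\]
By \eqref{fixed}, $\lim_\omega\cE_{u_n}(\eta_n)=0$, and Lemma \ref{connes} applies.
\end{proof}

\subsection{Local universality}

A tracial von Neumann algebra is \textbf{locally universal} if every separable tracial von Neumann algebra embeds into its ultrapower. Separable locally universal II$_1$ factors exist \cite{FHS}. We need one further result.

\begin{fact}[{\cite[Theorem A]{CDI}}]\label{envelope}
Every separable II$_1$ factor embeds into a II$_1$ factor generated by a unitary representation of a Kazhdan group.
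\end{fact}

\begin{cor}
Let $M_1$ and $M_2$ be II$_1$ factors. If $(M_1*_BM_2)\ot\cR$ is locally universal, then so is $M_1\ot\cR$ or $M_2\ot\cR$.
\end{cor}

\begin{proof}
By Fact \ref{envelope}, some character of a Kazhdan group generates a locally universal factor. This character is approximable in $(M_1*_BM_2)\ot\cR$. By Theorem \ref{bassserre}, the factor it generates embeds into $(M_i\ot\cR)^\omega$ for some $i$. Hence $M_i\ot\cR$ is locally universal.
\end{proof}

\section{Two Kazhdan groups}

\subsection{Linear systems}

The \textbf{solution group} of a finite linear system over $\mathbb Z/2\mathbb Z$ is generated by a central involution $J$ and one involution for each variable. For each equation, the variables occurring in it commute, and their product is $J^b$, where $b$ is the right-hand side. Write this presentation as $\langle X\mid W\rangle$, with $J\in X$. For a tracial von Neumann algebra $M$, set
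\[
\df(M):=\inf_{u\in U(M)^X}\Big(\|u_J+1\|_2^2+\sum_{w\in W}\|w(u)-1\|_2^2\Big).
\]

The following is the theorem LIN-MIP$^*=$ RE, stated in terms of solution groups.

\begin{fact}[\cite{LIN}]\label{lin}
There is an algorithm which, given a Turing machine $e$, produces a linear system and a rational $\delta_e>0$ with the following properties. Write $G_e$ for the solution group and $\df_e$ for the associated infimum.
\begin{enumerate}
\item If $e$ halts, then $G_e$ has a finite-dimensional unitary representation sending $J$ to $-1$.
\item If $e$ does not halt, then $\df_e(M_d(\mathbb C))\geq\delta_e$ for all $d$.
\end{enumerate}
\end{fact}

The translation from games is standard. A perfect finite-dimensional strategy yields a representation as in (1) \cite{CM}. An approximate matrix representation with $J$ close to $-1$ yields an almost perfect strategy, with explicit constants depending only on the system \cite{SV}.

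We next enlarge $G_e$ to a Kazhdan group without losing its finite quotients. Let $A_e$ be the group ring of $G_e$ over $\mathbb Z/2\mathbb Z$, and let
\[
\Gamma_e:=\EL_4(A_e)
\]
be the group generated by the elementary matrices. Ershov and Jaikin-Zapirain \cite{EJ} proved that $\EL_n(A)$ has property (T) for every finitely generated unital associative ring $A$ and every $n\geq3$. Thus $\Gamma_e$ is a Kazhdan group. It is generated by the finite set $S_e$ of elementary matrices whose off-diagonal entry is $1$ or a generator of $G_e$. Its relators can be computably enumerated, uniformly in $e$, because those of $G_e$ can.

By Whitehead's identity, $\operatorname{diag}(x,x^{-1})$ is an explicit product of elementary matrices for every unit $x$. The generators of $G_e$ are involutions, so
\[
g\mapsto\operatorname{diag}(g,g,g,g)
\]
is a homomorphism $G_e\to\Gamma_e$, given on generators by explicit words. We continue to write $J$ for the image of $J$, which is central in $\Gamma_e$.

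Let $\mathcal Q_e$ be the set of quotients of $\Gamma_e$ in which $J\neq1$. Identifying a quotient with its kernel in $F_{S_e}$, we view $\mathcal Q_e$ as a subset of the Cantor space of subsets of $F_{S_e}$. Its complement is \textbf{effectively open}, that is, a union of cylinder sets which can be computably enumerated. The enumeration is uniform in $e$.

\begin{lem}\label{finite}
If $e$ halts, then $\mathcal Q_e$ contains a finite group.
\end{lem}

\begin{proof}
Finitely generated linear groups are residually finite. By Fact \ref{lin}(1), $G_e$ therefore has a finite quotient $\overline G$ in which $J\neq1$. Take the image of $\Gamma_e$ in $\EL_4((\mathbb Z/2\mathbb Z)[\overline G])$.
\end{proof}

\subsection{A diagonal argument}

For a countable group $\Lambda$, consider the McDuff factor
\[
M(\Lambda):=L(\Lambda*F_2)\ot\cR=L((\Lambda*F_2)\times S_\infty),
\]
where $F_2$ is the free group of rank two and $S_\infty$ is the group of finitary permutations of $\mathbb N$.

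The use of undecidability in the next proof follows \cite{GH}. Its last step is the classical fact that the halting set is not semirecursive \cite{Jo}.

\begin{prop}\label{pair}
There are machines $e,f$ and groups $\Lambda_1\in\mathcal Q_e$ and $\Lambda_2\in\mathcal Q_f$ such that
\[
\df_f(M(\Lambda_1))\geq\delta_f\quad\text{and}\quad\df_e(M(\Lambda_2))\geq\delta_e.
\]
\end{prop}

\begin{proof}
Write $e\to f$ if $\df_f(M(\Lambda))<\delta_f$ for every $\Lambda\in\mathcal Q_e$. We must find $e$ and $f$ for which neither $e\to f$ nor $f\to e$ holds.

We first check that the relation $\to$ is computably enumerable. By the Kaplansky density theorem, the infimum defining $\df_f(M(\Lambda))$ may be restricted to unitaries $\exp(ia)$, where $a$ is the image of a self-adjoint element of
\[
\mathbb Q(i)[(F_{S_e}*F_2)\times S_\infty].
\]
The exponential series converges effectively in the $\ell^1$-norm. The defect of such a tuple can therefore be computed to any precision from finitely many questions about the kernel of $F_{S_e}\to\Lambda$. Consequently, there is an effectively open set $O_{e,f}$, given uniformly in $e$ and $f$, which contains a given $\Lambda\in\mathcal Q_e$ precisely when $\df_f(M(\Lambda))<\delta_f$. Now $e\to f$ holds if and only if $O_{e,f}$ and the complement of $\mathcal Q_e$ cover the Cantor space. By compactness, this is witnessed by finitely many of the enumerated cylinders.

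Next, if $e\to f$ and $e$ halts, then $f$ halts. Indeed, take a finite $\Lambda\in\mathcal Q_e$ by Lemma \ref{finite}. The group $(\Lambda*F_2)\times S_\infty$ is locally residually finite, so $M(\Lambda)$ embeds into an ultraproduct of matrix algebras. Hence $\df_f(M_d(\mathbb C))<\delta_f$ for some $d$, and $f$ halts by Fact \ref{lin}(2).

By the double recursion theorem, there are machines $e$ and $f$ which behave as follows. Both run the same enumeration of $\to$ until one of the pairs $(e,f)$ and $(f,e)$ appears. If $(e,f)$ appears first, then $e$ halts and $f$ runs forever. Otherwise, if $(f,e)$ appears, then $f$ halts and $e$ runs forever. Either event contradicts the preceding paragraph. So neither pair ever appears, as desired.
\end{proof}

\section{Tensor squares}
\setcounter{subsection}{1}

We can now prove the result announced in the introduction.

\begin{thm}\label{main}
There are Kazhdan groups $\Lambda_1$ and $\Lambda_2$ such that
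\[
M:=L(\Lambda_1*\Lambda_2)\ot\cR
\]
is a McDuff factor and $L(\Lambda_1\times\Lambda_2)$ does not embed into any ultrapower of $M$. In particular, $M\ot M$ does not embed into any ultrapower of $M$.
\end{thm}

\begin{proof}
Take $e$, $f$, $\Lambda_1$ and $\Lambda_2$ from Proposition \ref{pair}. Both groups have property (T), being quotients of Kazhdan groups. Let $J_i\in\Lambda_i$ be the image of $J$, a nontrivial central involution. If $\Lambda_1$ were finite, then $G_e$ would have a finite-dimensional representation with $J\mapsto-1$, giving $\df_e(M(\Lambda_2))=0$. Thus $\Lambda_1$ is infinite, and similarly so is $\Lambda_2$. In particular, $M$ is a McDuff factor.

Suppose that $L(\Lambda_1\times\Lambda_2)\subseteq M^\omega$. The projection
\[
z:=\tfrac14(1-J_1)(1-J_2)
\]
is central in $L(\Lambda_1\times\Lambda_2)$ and has trace $1/4$. Since $M$ is McDuff, $zM^\omega z\cong M^\omega$. Therefore $\varphi(g):=4\tau(zg)$ is a trace on the Kazhdan group $\Lambda_1\times\Lambda_2$ which is approximable in $M$, and $\varphi(J_1)=\varphi(J_2)=-1$.

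Now
\[
M\subseteq\big(L(\Lambda_1*F_2)*L(\Lambda_2*F_2)\big)\ot\cR.
\]
By Theorem \ref{bassserre}, some trace $\psi$ dominated by $\varphi$ is approximable in $M(\Lambda_1)$ or in $M(\Lambda_2)$. By symmetry, assume the former. Since $\varphi$ vanishes on $(1+J_2)^*(1+J_2)$, so does $\psi$. Hence the composition
\[
G_f\to\Lambda_2\to U(M(\Lambda_1)^\omega)
\]
sends $J$ to $-1$. Lifting the generators gives $\df_f(M(\Lambda_1))=0$, contrary to Proposition \ref{pair}.

The last assertion follows because $L(\Lambda_1\times\Lambda_2)\subseteq M\ot M$.
\end{proof}

\begin{cor}
For this factor $M$, the ultrapower $M^\omega$ contains copies of $M*M$ and of $M\ot\cR$, but it does not contain two commuting copies of $M$.
\end{cor}

\begin{proof}
The first copy is provided by \cite{Po1} and the second by the McDuff property. Two commuting subfactors of a tracial von Neumann algebra generate their tensor product, so the last assertion follows from Theorem \ref{main}.
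\end{proof}

\begin{remark}
The groups $\Gamma_e$ and $\Gamma_f$ are recursively presented, but their quotients $\Lambda_1$ and $\Lambda_2$ are obtained by compactness. The proof does not show that they can be chosen to be finitely presented.
\end{remark}

We have separated only the first two tensor powers, which leaves the following open.

\begin{question}
Is there a McDuff factor whose finite tensor powers have pairwise distinct universal theories?
\end{question}

\end{document}
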